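\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sd}{\mathcal{S}^{\downarrow}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\un}{\mathbf{1}}

\begin{document}

\title{On the existence of the standard coalescent\\ for homogeneous kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard additive coalescent is the limit of the additive coalescent started from $n$ equal masses. Aldous asked for the analogous object for a general homogeneous kernel. We show that it need not exist. For every degree $\gamma\in[0,1)$ there is an open set of kernels comparable with $(x+y)^\gamma$ for which there is no limit, and subsequences produce a continuum of mutually singular eternal coalescents. For kernels close to the constant one, we prove that the limit does exist.
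\end{abstract}

\noindent{\bf A.M.S. Classification.} 60 J 90, 60 K 35, 60 J 25.

\section{Introduction}

Let $K$ be a symmetric positive function on $(0,\infty)^2$. The $K$-coalescent is the Markov chain on finite collections of masses in which any two masses $x$ and $y$ are replaced by $x+y$ at rate $K(x,y)$. We take the total mass equal to 1 and rank the masses. The states then lie in
$$\Sd=\Big\{\bx=(x_j)_{j\ge1}:\ x_1\ge x_2\ge\dots\ge0,\ \sum_jx_j\le1\Big\},$$
which is compact for the uniform distance. We write $\cS_k$ for the set of sequences with sum 1 and at most $k$ nonzero terms, and $(X^n(\tau),\tau\ge0)$ for the $K$-coalescent started from $n$ masses $1/n$.

For $K(x,y)=x+y$, Evans and Pitman \cite{EP} proved that $X^n(\cdot+\frac12\ln n)$ converges in law. The limit is the standard additive coalescent of Aldous and Pitman \cite{AP98}. Unequal initial masses lead to other eternal additive coalescents, which were classified in \cite{AP00} and rebuilt from bridges by Bertoin \cite{Be}. Basdevant \cite{Ba} showed that the standard one serves as a reference law for many of them: their laws have an explicit density with respect to it on time intervals bounded from below. All these results rest on exact formulas.

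In his survey \cite{Al}, Aldous asked what remains of this picture, and first of all of the standard coalescent itself, for a general homogeneous kernel. We consider
\begin{equation}\label{kernel}
K(x,y)=(x+y)^\gamma\,w\Big(\frac{x}{x+y}\Big),\qquad 0\le\gamma<1,
\end{equation}
where $w$ is a strictly positive element of the space $\mathcal W$ of $\mathcal C^1$ functions on $[0,1]$ with $w(s)=w(1-s)$. When $\gamma<1$, macroscopic clusters appear in a time of order 1, so no time shift is needed and the entrance time is $0$ instead of $-\infty$. By an \emph{eternal $K$-coalescent} we mean a $K$-coalescent $(X(\tau),\tau>0)$ with values in $\bigcup_k\cS_k$ whose largest mass tends to $0$ as $\tau\to0$. For $K=1$, the limit of $X^n$ is Kingman's coalescent. Fournier \cite{Fo} constructed a coalescent starting from infinitesimal masses for kernels of the type $x^\gamma+y^\gamma$, $0<\gamma<1$. We know of no published result that decides the convergence of $X^n$ for a non-constant kernel of the form (\ref{kernel}).

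Our main result says that there is in general no standard coalescent.

\begin{theo}\label{main}
For every $\gamma\in[0,1)$ there is a nonempty open subset of $\mathcal W$, made of strictly positive functions, on which the kernel (\ref{kernel}) has the following properties.
\begin{enumerate}
\item For every sufficiently small $\tau>0$, $X^n(\tau)$ does not converge in law as $n\to\infty$.
\item For every sufficiently large $k$, the state of $X^n$ when exactly $k$ clusters remain does not converge in law as $n\to\infty$.
\item There is a family $(\PP_\lambda,\,1\le\lambda\le\sqrt2)$ of laws of eternal $K$-coalescents which are pairwise singular on every time interval $(0,\tau]$. Each of them is the limit of a subsequence of $(X^n)$, in the sense of finite-dimensional distributions.
\end{enumerate}
\end{theo}

Since the set is open, $w$ may be taken polynomial. For $\gamma=0$ the kernel is then a rational function lying between two positive constants. The second assertion does not involve the clock, so the failure is not due to a wrong normalization of time. The singularity in the third assertion is located at the entrance time, which the intervals of \cite{Ba} exclude. The contrast with the additive case is that all the laws $\PP_\lambda$ come from equal initial masses.

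The opposite behaviour also occurs on an open set.

\begin{theo}\label{positive}
There is $\epsilon>0$ with the following property. If $w$ is $\mathcal C^2$ and $\gamma+\|w-1\|_{\mathcal C^2}\le\epsilon$, then for every $\tau>0$, $X^n(\tau)$ converges in law to a limit with total mass 1. If moreover $\gamma=0$, there is exactly one law of an eternal $K$-coalescent, and the finite-dimensional distributions of $X^n$ converge to it.
\end{theo}

Let us describe the mechanism behind Theorem \ref{main}. Call $\log_2x$ modulo 1 the phase of a mass $x$. When two nearly equal masses merge, their phases are averaged. Kernels that favour such mergers therefore create peaks along a geometric progression of ratio 2. This was observed formally and numerically by Herrmann, Niethammer and Vel\'azquez \cite{HNV}. Oscillations for the purely diagonal kernel were established in \cite{LNV}. Bonacini, Niethammer and Vel\'azquez \cite{BNV} proved the stability of peaks in a coagulation-fragmentation equation whose coagulation kernel is supported near the diagonal, and we borrow from them the idea of a variance-like functional. For the kernels of \cite{LNV,BNV} the progression is exactly invariant. For ours all pairs interact, and no progression is invariant.

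Peaks in the mean-field equation are not enough to give Theorem \ref{main}. The coalescent goes through about $\log_2n$ generations, and a generation with $N$ clusters has fluctuations of order $N^{-1/2}$. If the dynamics amplified them strongly, the phase would be randomized, and $X^n$ might converge to a limit with a uniform phase. The hydrodynamic limits of \cite{No,CF} cover a bounded number of generations and cannot exclude this. The main step of our proof is a hydrodynamic limit that stays valid until a bounded number of clusters remain (Proposition \ref{hydro}). It shows that the last clusters still remember the initial phase $-\log_2n$. Our arguments do not cover the degree $\gamma=1$.

Section 2 contains the proof of Theorem \ref{main}. In Section 3 we estimate the second derivatives of the semigroup and deduce Theorem \ref{positive}.

\section{Proof of Theorem \ref{main}}

Fix $\gamma\in[0,1)$ and set $p=1-\gamma$, $\ell(t)=t^{1/p}$ and $A=512/p$. Fix smooth functions $k_0,k_1:\mathbb R_+\to[0,1]$ such that $k_0=1$ on $[0,1.43]$, $k_0=0$ on $[1.44,\infty)$, $k_1=0$ on $[0,1]$ and $k_1=1$ on $[2,\infty)$. With $r=\max(x/y,y/x)$ and a small parameter $\eta>0$, let $K=K_0+K_1+K_2$, where
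$$K_0=(x+y)^\gamma k_0(r),\qquad K_1=A(x+y)^\gamma k_1(\eta r),\qquad K_2=\eta^2(x+y)^\gamma w_2\Big(\frac x{x+y}\Big).$$
Here $w_2$ is any element of $\mathcal W$ with $\|w_2-1\|_\infty+\|w_2'\|_\infty<1/2$. For a given $\eta$, the corresponding functions $w$ form an open set. The part $K_0$ aligns the phases, $K_1$ removes the very small clusters left behind, and $K_2$ makes $w$ positive.

We put $h=\eta^p\ge\eta$. Every statement below holds for $\eta$ small enough. The letters $c,C$ denote positive constants that depend only on $\gamma,k_0,k_1$, whereas $C'$ may also depend on $\eta$.

\subsection{The mean-field equation}

Write $\Delta\phi(x,y)=\phi(x+y)-\phi(x)-\phi(y)$. It is convenient to start Smoluchowski's equation at time 1:
$$\frac d{dt}\nu_t(\phi)=Q(\nu_t)(\phi):=\frac12\iint K\,\Delta\phi\;\nu_t(dx)\nu_t(dy),\qquad \nu_1=\delta_1 .$$
Since $K\le C(1+x+y)$, it has a unique global solution, which conserves mass and has a locally bounded second moment \cite[Theorem 2.1]{No}. The probability measures $\mu_t(dx)=x\nu_t(dx)$ satisfy
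$$\frac d{dt}\mu_t(f)=\mu_t(\cG_tf),\qquad \cG_tf(x)=\int\frac{K(x,y)}y\big(f(x+y)-f(x)\big)\mu_t(dy).$$
Let $(\xi_t,t\ge1)$ be the chain with generator $\cG_t$ started from 1; this is the tagged particle of \cite{DFT}. It does not explode, because $\cG_t$ maps the identity to a function of at most linear growth. Its forward equation thus has a unique probability solution, and $\xi_t$ has law $\mu_t$.

Set $F_t(x)=\mu_t((0,x])$ and
$$B=(1-2^{-p/2})^{-2},\qquad M=8^{1/p},\qquad a=(4B)^{-1/p},\qquad \eta_*=a\eta/2 .$$

\begin{lem}\label{apriori}
For all $t\ge1$ and $x>0$,
$$F_t(x)\le B\,\frac{x^p}t\min\Big(1,\frac x{\eta_*\ell(t)}\Big),\qquad \EE\xi_t\le M\ell(t),\qquad \mu_t\big([a\ell(t),4M\ell(t)]\big)\ge\frac12 .$$
\end{lem}

\begin{proof}
Keeping only the mergers of two masses in $(x/\sqrt2,x]$, we get
$$\partial_tF_t(x)\le-x^{-p}\big(F_t(x)-F_t(x/\sqrt2)\big)^2 .$$
The bound $F_t(x)\le Bx^p/t$ is clear for $x<1$ and for $t=1$. If it holds at $x/\sqrt2$ for all $t$, then $\partial_tF_t(x)\le-Bx^p/t^2$ whenever $F_t(x)\ge Bx^p/t$, so it holds at $x$. It follows for all $x$ by induction.

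Next, $g(t)=\EE\xi_t$ satisfies
$$g'=\iint K\,d\mu_td\mu_t\le4g^\gamma+4A\int x^\gamma F_t(\eta x)\mu_t(dx)\le4g^\gamma+4ABh\,g/t .$$
When $8ABh\le1$, the function $M\ell(t)$ is a supersolution. This gives the second bound. The third follows from Markov's inequality and $F_t(a\ell(t))\le1/4$.

Finally let $1\le x\le\eta_*\ell(t)$. If $x'\le x$ and $y\in[a\ell(t),4M\ell(t)]$, then $K_1(x',y)/y\ge A/(32t)$. Hence $\partial_tF_t(x)\le-(1+1/p)F_t(x)/t$. Integrating from the time at which $x=\eta_*\ell(t)$ completes the first bound.
\end{proof}

We record some consequences. For all $x>0$,
\begin{equation}\label{rates}
\int\frac{K_0}{x+y}\mu_t(dy)\le\frac Ct,\qquad\int_{y\le x}\frac{K_1}{x+y}\mu_t(dy)\le\frac{Ch}t,\qquad\int_{y\le x}\frac{K_2}{x+y}\mu_t(dy)\le\frac{Ch^2}t .
\end{equation}
Summing over dyadic intervals gives
\begin{equation}\label{number}
\int y^{-p}\mu_t(dy)\le\frac{C\ln(1/h)}t,\qquad \ell(t)\nu_t(1)\le C\eta^{-\gamma}\ln(1/\eta)\le\frac1{2\eta}.
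\end{equation}
Call a jump from $x$ to $x+y$ \emph{small} if $y<x/1.44$, and \emph{large} otherwise. Small jumps do not involve $K_0$, so (\ref{rates}) yields
\begin{equation}\label{small}
\int_{y<x/1.44}\frac Ky\Big(\frac yx\Big)^j\mu_t(dy)\le\frac{Ch^j}t,\qquad j=1,2 .
\end{equation}

\subsection{Concentration near a geometric progression}

Let $\omega=2\pi/\ln2$, $Z(x)=x^{i\omega}$ and $m(t)=\mu_t(Z)$. Given $\lambda>0$, the letter $z$ denotes a point of $\lambda2^{\mathbb Z}$. We put $J_z=(z/\sqrt2,z\sqrt2]$, $I_z=[0.999z,1.001z]$ and
$$V(x)=\min_z\frac{(x-z)^2}z,\qquad v(x)=\frac{V(x)}x,\qquad\cV_\lambda(t)=\mu_t(v)=\nu_t(V).$$
The minimum is attained at the $z$ for which $x\in J_z$. The function $V$ is Lipschitz with $V(0+)=0$, $v\le1$, and $v$ is comparable with $|Z-\lambda^{i\omega}|^2$. Hence $\cV^*(t)=\min_\lambda\cV_\lambda(t)$ is comparable with $1-|m(t)|^2$. A mass is \emph{good} if it lies in some $I_z$, and \emph{bad} otherwise. Bad masses satisfy $v\ge c$.

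\begin{prop}\label{peaks}
Let $T=\exp(h^{-1/8})$. For every $t_*\ge1$ there is $\lambda$ such that
\begin{equation}\label{ordered}
\cV_\lambda(t)\le2h^{3/2}\qquad\mbox{for all }t\in[t_*,Tt_*].
\end{equation}
Moreover $|m(t)|\ge0.9$ and $|m'(t)|\le Ch^{3/4}/t$ for all $t\ge1$.
\end{prop}

The proof needs three lemmas. The first shows that $\cV_\lambda$ almost decreases, at a rate given by
$$D(t)=\iint\frac{K(x,y)}{x+y}\,|Z(x)-Z(y)|^2\mu_t(dx)\mu_t(dy).$$

\begin{lem}\label{dissipation}
At any time at which $\cV_\lambda(t)\le2h^{3/2}$, we have
\begin{equation}\label{local}
x^{-p}\int_{(0,x]}v\,d\mu_t\le\frac{Ch^{1/4}}t\qquad\mbox{for all }x>0,
\end{equation}
and $\cV_\lambda'(t)\le-cD(t)+Ch^{7/4}/t$.
\end{lem}

\begin{proof}
For $x\ge\eta^{5/4}\ell(t)$, (\ref{local}) follows from the assumption. For smaller $x$ it follows from Lemma \ref{apriori}. We now split $\cV_\lambda'=\frac12\iint\frac{K}{xy}\Delta V\,d\mu_td\mu_t$ and $D$ according to the three parts of $K$.

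\emph{The part $K_0$.} Suppose that one of the two masses is good. By symmetry and scaling, say $y\in I_z$ with $z=1$. Then $0.69375\le x\le1.44144$ and
$$V(x+y)\le\tfrac12(x+y-2)^2=(x-1)^2+V(y)-\tfrac12(x-y)^2 .$$
We claim that $(x-1)^2-V(x)\le\frac14(x-y)^2$. The left side vanishes on $J_1$. For $x>\sqrt2$ it equals $(x^2-2)/2<0.039$, while the right side exceeds $0.042$. For $x\le1/\sqrt2$ it equals $1/2-x^2<0.019$, while the right side exceeds $0.021$. Thus $\Delta V\le-\frac14(x-y)^2$, and so
$$\frac{\Delta V}{xy}\le-c\,\frac{|Z(x)-Z(y)|^2}{x+y}.$$
If both masses are bad, both sides of this inequality are at most $Cv(x)v(y)/x$ in absolute value. By (\ref{local}), such pairs contribute at most $Ch^{1/4}\cV_\lambda/t$ to $\cV'_\lambda$ and to $D$.

\emph{The part $K_1$.} Let $y\le\eta x$ and $x\in J_z$. Since $V(x+y)\le(x+y-z)^2/z$ and $|Z(x)-Z(y)|^2\le C(v(x)+v(y))$,
$$\frac{\Delta V}y\le-v(y)+C\sqrt{v(x)}+C\eta\le-c|Z(x)-Z(y)|^2+C\sqrt{v(x)}+C\eta .$$
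By (\ref{rates}), the last two terms contribute at most $Ch(\sqrt{\cV_\lambda}+\eta)/t$.

\emph{The part $K_2$.} As $|\Delta V|\le C\min(x,y)$, it contributes at most $Ch^2/t$ to $\cV'_\lambda$ and to $D$.
\end{proof}

In the next two lemmas we assume (\ref{ordered}) for some $t_*$ and $\lambda$, and all times lie in $[t_*,Tt_*]$. The bad masses then have $\mu_t$-measure at most $Ch^{3/2}$. Let $\chi$ be equal to 1 on $[0.999,1.001]$, to 0 outside $[0.9,1.1]$, and affine in between. Put $\chi_z=\chi(\cdot/z)$. Then
\begin{equation}\label{shell}
\cG_t\chi_z\ge cz^{-p}\mu_t(I_{z/2})\,\chi_{z/2}-Cz^{-p}\big(\mu_t(I_z)+h\big)\chi_z-\frac{Ch}t\un_{[0.9z,1.1z]} .
\end{equation}
Indeed, the first term comes from $\chi_z(x+y)\ge\chi_{z/2}(x)$ for $y\in I_{z/2}$. The second bounds the loss by large jumps from $x\in[0.9z,1.1z]$. For these jumps, the part $K_0$ requires $y$ to be bad or in $I_z$, and $(K_1+K_2)/y\le Chz^{-p}$. The third term bounds the loss by small jumps, by (\ref{small}).

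\begin{lem}\label{lower}
Fix a constant $M_1\ge1$. There is $c=c(M_1)>0$ such that $\mu_t(I_z)\ge cz^p/t$ whenever $t\ge h^{-2}t_*$ and $\eta\ell(t)/M_1\le z\le M_1\ell(t)$.
\end{lem}

\begin{proof}
Let $s_1=(z/4M)^p$ and $s_2=(2z/a)^p$. Suppose first that $s_2\le t$. In this case we only use $t\ge h^{-2}t_*/2$, which ensures $s_1\ge t_*$.

Let $g$ be equal to 1 up to $1.1z$, to 0 beyond $1.2z$, and affine in between. By Lemma \ref{apriori}, $\mu_s(g)$ decreases by at least $1/2$ on $[s_1,s_2]$. We have $0\le g(x)-g(x+y)\le Cy/(x+y)$. If $x$ and $y$ are good, $K_0(x,y)>0$ and $g(x+y)<g(x)$, then $x,y\in I_z$. Together with (\ref{rates}) this gives
$$-\frac d{ds}\mu_s(g)\le Cz^{-p}\big(\mu_s(I_z)+h\big)\qquad\mbox{on }[s_1,s_2].$$
Hence $\mu_{s_0}(I_z)\ge c$ for some $s_0\in[s_1,s_2]$.

By (\ref{shell}), $q(s)=\mu_s(\chi_z)+h^{3/2}$ satisfies $q'\ge-Cz^{-p}(q+h)q$ for $s\ge s_0$, that is,
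$$(1/q)'\le Cz^{-p}(1+h/q).$$
Since $htz^{-p}\le C$, Gronwall's lemma gives $q(t)\ge cz^p/t$. This proves the claim, because $q(t)-\mu_t(I_z)\le Ch^{3/2}$ and $z^p/t\ge ch$.

Suppose now that $s_2>t$. Let $j\le C$ be the least integer for which $z'=2^{-j}z\le a\ell(t/2)/2$. By the first case, $\mu_s(I_{z'})\ge c$ on $[t/2,t]$. On this interval, (\ref{shell}) gives $\frac d{ds}\mu_s(\chi_{2z'})\ge(c-C\mu_s(\chi_{2z'}))/t$. Hence $\mu_s(I_{2z'})\ge c$ on $[3t/4,t]$, with a new constant. We reach $z$ after $j$ such steps.
\end{proof}

The last lemma is a Poincar\'e inequality over a time window.

\begin{lem}\label{poincare}
Let $t_1=h^{-2}t_0$, with $[t_0,2t_1]\subset[t_*,Tt_*]$. Then $\cV^*(t_0)\le C\cI$, where
$$\cI=\ln^2(1/h)\int_{t_0}^{2t_1}\Big(D(u)+\frac{h^2}u\Big)du .$$
\end{lem}

\begin{proof}
Write $Z_u=Z(\xi_u)$. We first prove that
\begin{equation}\label{slow}
\EE|Z_t-Z_s|^2\le C\cI\qquad\mbox{for }s,t\in[t_0,2t_1].
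\end{equation}
Since $Z(x+y)=Z((x+y)/2)$ and $1.44<2$, we have
\begin{equation}\label{near}
|Z(x+y)-Z(x)|\le\omega|\ln(y/x)|\le C|Z(x)-Z(y)|\qquad\mbox{if }r\le1.44 .
\end{equation}
If $y>1.44x$, then $|Z(x+y)-Z(x)|\le|Z(x)-Z(y)|+\omega x/y$. By (\ref{rates}) and (\ref{small}), it follows that
$$\iint\frac Ky|Z(x+y)-Z(x)|^2d\mu_ud\mu_u\le C\Big(D(u)+\frac{h^2}u\Big).$$
This controls the martingale part of $Z_t-Z_s$. The rate of large jumps is at most $C\ln(1/h)/u$ by (\ref{number}). The Cauchy--Schwarz inequality for the large jumps and (\ref{small}) for the small ones therefore give
$$u\,\EE|\cG_uZ(\xi_u)|^2\le C\ln(1/h)\big(D(u)+h^2/u\big).$$
Applying the Cauchy--Schwarz inequality in time to the drift part yields (\ref{slow}).

Next we choose a range of masses. We have $\int K(x,y)\mu_u(dy)\le C(x+\ell(u))^\gamma$. Jensen's inequality then gives $\EE(\xi_{2t_1}\,|\,\xi_{t_0}=x)\le C\ell(t_1)$ for $x\le\ell(t_1)$. So there is a constant $M_0\ge4M\ell(2)$ such that
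\begin{equation}\label{return}
\PP\big(\xi_{2t_1}\le M_0\ell(t_1)\,\big|\,\xi_{t_0}=x\big)\ge1/2\qquad\mbox{for }x\le\ell(t_1).
\end{equation}
Let $z_0<\dots<z_N$ be the points $z$ for which $J_z$ meets $[\eta_*\ell(t_1),M_0\ell(t_1)]$, and let $\pi_j=z_j^p/t_1$. By Lemmas \ref{apriori} and \ref{lower},
$$c\pi_j\le\mu_u(I_{z_j})\le\mu_u(J_{z_j})\le C\pi_j\qquad\mbox{for }u\in[t_1,2t_1].$$
Choose $s\in[t_1,4t_1/3]$ and $t\in[5t_1/3,2t_1]$ with $t_1D(s)\le3\cI$ and $t_1D(t)\le3\cI$. Let $\zeta_j(u)$ be the mean of $Z$ on $I_{z_j}$ under $\mu_u$. On $J_z\times I_z$ we have $r\le1.43$, so Jensen's inequality gives
\begin{equation}\label{within}
\sum_j\int_{J_{z_j}}|Z-\zeta_j(u)|^2d\mu_u\le Ct_1D(u)\le C\cI,\qquad u\in\{s,t\}.
\end{equation}

We now compare neighbouring means. Condition on $\xi_s\in I_{z_j}$, and let $\alpha(u)$ and $\beta(u)$ be the expectations of $\chi_{z_j}(\xi_u)$ and $\chi_{2z_j}(\xi_u)$. Then $\alpha(s)=1$, and (\ref{shell}) gives
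$$t_1\alpha'\ge-C\alpha-Ch,\qquad t_1\beta'\ge c\alpha-C\beta-Ch .$$
Hence $\alpha(t)\ge c$ and $\beta(t)\ge c$. For $j<N$ and $j'\in\{j,j+1\}$, the disjoint events $\{\xi_s\in I_{z_j},\,\xi_t\in J_{z_{j'}}\}$ thus have probability at least $c\pi_j$. On each of them we write
$$|\zeta_j(s)-\zeta_{j'}(t)|\le|\zeta_j(s)-Z_s|+|Z_s-Z_t|+|Z_t-\zeta_{j'}(t)|.$$
With (\ref{slow}) and (\ref{within}), we obtain $\sum_{j<N}\pi_j|\zeta_{j+1}(t)-\zeta_j(t)|^2\le C\cI$. Put $\zeta=\zeta_N(t)$. Since
$$\sqrt{\pi_j}\,|\zeta_j(t)-\zeta|\le\sum_{j\le l<N}2^{-p(l-j)/2}\sqrt{\pi_l}\,|\zeta_{l+1}(t)-\zeta_l(t)|,$$
Young's inequality gives $\sum_j\pi_j|\zeta_j(t)-\zeta|^2\le C\cI$. By (\ref{within}), the integral of $|Z-\zeta|^2d\mu_t$ over $[\eta_*\ell(t_1),M_0\ell(t_1)]$ is at most $C\cI$.

The same bound holds for the integral over $(0,\eta_*\ell(t_1)]$. Indeed, for $x$ in this interval and $y\in[a\ell(t),4M\ell(t)]$ we have $K/(x+y)\ge c/t_1$. It then suffices to integrate
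$$|Z(x)-\zeta|^2\le2|Z(x)-Z(y)|^2+2|Z(y)-\zeta|^2$$
over these $x$ and $y$.

Finally, (\ref{return}) and (\ref{slow}) give
$$\EE\big(|Z_{t_0}-\zeta|^2;\,\xi_{t_0}\le\ell(t_1)\big)\le2\,\EE\big(|Z_{t_0}-\zeta|^2;\,\xi_t\le M_0\ell(t_1)\big)\le C\cI ,$$
while $\PP(\xi_{t_0}>\ell(t_1))\le Mh^2\le C\cI$. So the variance $1-|m(t_0)|^2$ of $Z_{t_0}$ is at most $C\cI$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{peaks}]
Suppose that $\cV_\lambda(t_*)\le h^{3/2}$. Lemma \ref{dissipation} and continuity give (\ref{ordered}), together with
\begin{equation}\label{budget}
\cV_\lambda(t)+c\int_{t_*}^tD(u)du\le\cV_\lambda(t_*)+Ch^{13/8}\qquad\mbox{on }[t_*,Tt_*].
\end{equation}
It is thus enough to prove that $\cV^*\le h^{3/2}$ at all times. Since $\cV_1(1)=0$, this holds on $[1,T]$.

Assume that it holds at $t_*$. The interval $[t_*,Tt_*]$ contains at least $ch^{-1/8}/\ln(1/h)$ disjoint windows of the form $[t_0,2h^{-2}t_0]$. By (\ref{budget}), one of them has $\cI\le Ch^{13/8}\ln^3(1/h)$. We apply Lemma \ref{poincare}, and then (\ref{budget}) started at $t_0$ with the best $\lambda$ for that time. This gives
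$$\cV^*(Tt_*)\le Ch^{13/8}\ln^3(1/h)\le h^{3/2},$$
and the first assertion follows by induction. It implies $|m|\ge0.9$.

In $m'(t)=\mu_t(\cG_tZ)$, the parts $K_1$ and $K_2$ contribute at most $Ch/t$, by (\ref{rates}) and the bound $|Z(x+y)-Z(x)|\le Cy/(x+y)$. The part $K_0$ contributes at most $C\sqrt{\cV^*(t)}/t$, by (\ref{near}) and (\ref{rates}).
\end{proof}

\subsection{Amplification of errors}

Let $\theta=p/8$. We use test functions $\phi(x)=\int_0^x\phi'(y)dy$, with $\phi'$ Borel, and the norms
$$\|\phi\|_1=\sup_xx^\theta|\phi'(x)|,\qquad\|\phi\|_0=\sup_xx^{\theta-1}|\phi(x)|\le2\|\phi\|_1 .$$
The norm dual to $\|\cdot\|_1$ on signed measures is
$$\|\rho\|=\int_0^\infty x^{-\theta}\big|\rho((x,\infty))\big|\,dx .$$
This is the distance of Fournier and Lauren\c cot \cite{FL}, also used in \cite{CF}. Over a time interval $[1,L]$, Gronwall's lemma only bounds the amplification of errors by $L^C$. We need an exponent smaller than that of the fluctuations, and the peak structure provides one.

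\begin{lem}\label{linear}
There is a constant $L\ge2^{12}$, independent of $\eta$, with the following property. Let $1\le t\le L$. Let $(b_s,1\le s<t)$ be a measurable family of measures such that, for some fixed $\lambda$ and all $s$ and $x$,
\begin{equation}\label{H}
\int_{[x,2x]}y^\gamma db_s\le\frac{9B}s,\qquad\int_{[x,2x]}y^\gamma\sqrt{v}\,db_s\le h^{1/10},\qquad\int(1+y)\,db_s\le\frac1\eta .
\end{equation}
Set $\cL_s\phi(x)=\int K(x,y)\Delta\phi(x,y)b_s(dy)$. For every terminal value $\phi_t$ with $\|\phi_t\|_1\le1$, the equation $\partial_s\phi_s+\cL_s\phi_s=0$ has a solution on $[1,t]$ such that $\|\phi_s\|_1\le L^{1/8}$ and
\begin{equation}\label{loss}
|(\cL_s\phi_s)'(x)|\le C'(1+x^\gamma)x^{-\theta}.
\end{equation}
\end{lem}

\begin{proof}
In this proof $C$ does not depend on $L$. By (\ref{H}), for each fixed $\alpha>0$,
\begin{equation}\label{sums}
\int_{y\le x}y^{\gamma+\alpha}db_s\le\frac{C_\alpha x^\alpha}s,\qquad\int_{y\ge x}y^{\gamma-\alpha}db_s\le\frac{C_\alpha x^{-\alpha}}s .
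\end{equation}
We shall also use
\begin{equation}\label{increments}
|\Delta\phi(x,y)|\le3\|\phi\|_1\min(x,y)^{1-\theta},\qquad|\Delta\phi(x,y)+\phi(x)|\le\|\phi\|_1xy^{-\theta}.
\end{equation}
The derivatives of the kernel satisfy $|\partial_xK_0|\le Cx^{\gamma-1}$, $|\partial_xK_2|\le2\eta^2(x+y)^{\gamma-1}$ and
$$|\partial_xK_1|\le C(x+y)^{\gamma-1}\un_{\{\eta r\ge1\}}+Cx^{-1}(x+y)^\gamma\un_{\{1\le\eta r\le2\}} .$$
In particular $\int_{y\ge x}|\partial_xK_1|\,db_s\le C/(sx)$. The absorption rate $\kappa_s(x)=\int_{y\ge x}K_1\,db_s$ therefore satisfies $|\kappa_s'(x)|\le C/(sx)$.

\emph{Step 1: existence and a rough bound.} We have
$$(\cL_s\phi)'(x)=\int K(x,y)\big(\phi'(x+y)-\phi'(x)\big)b_s(dy)+\mathcal B_s\phi(x),\qquad\mathcal B_s\phi=\int\partial_xK\,\Delta\phi\,db_s .$$
To estimate $\mathcal B_s\phi$, use $|\Delta\phi|\le C\|\phi\|_0x^{1-\theta}$ for $K_0$, the second bound of (\ref{increments}) for $K_1$ when $y\ge x/\eta$, and the first bound in the other cases. With (\ref{sums}) this gives
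$$|\mathcal B_s\phi(x)|\le\frac Cs\big(\|\phi\|_0+\eta^\theta\|\phi\|_1\big)x^{-\theta}.$$
The other term in $(\cL_s\phi)'$ is the generator of a nondecreasing, non-explosive jump process $Y$, applied to $\phi'$. Picard iteration solves the equation
$$\phi_s'(x)=\EE\Big(\phi_t'(Y_t)+\int_s^t\mathcal B_u\phi_u(Y_u)du\ \Big|\ Y_s=x\Big),$$
and integration in $x$ shows that $\partial_s\phi_s+\cL_s\phi_s=0$. Since $x^{-\theta}$ decreases,
\begin{equation}\label{N1}
\|\phi_s\|_1\le1+C\int_s^t\big(\|\phi_u\|_0+\eta^\theta\|\phi_u\|_1\big)\frac{du}u .
\end{equation}
Hence $\|\phi_s\|_1\le L^C$. The bound (\ref{loss}) follows from this and the last condition in (\ref{H}).

\emph{Step 2: reduction to the progression.} Put $\beta_z=b_s(J_z)\le Cz^{-\gamma}/s$. We claim that
\begin{equation}\label{model}
-\partial_s\phi_s(x)=\sum_zK_0(x,z)\beta_z\,\Delta\phi_s(x,z)-\kappa_s(x)\phi_s(x)+E_s(x),
\end{equation}
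with $|E_s(x)|\le Ch^{1/10}L^Cx^{1-\theta}$. The function $y\mapsto K_0(x,y)\Delta\phi_s(x,y)$ is supported in $[x/1.44,1.44x]$, and its Lipschitz constant is at most $CL^Cx^{\gamma-\theta}$. Moreover $|y-z|\le Cy\sqrt{v(y)}$ on $J_z$. So, by the second condition in (\ref{H}), replacing each $y\in J_z$ by $z$ produces an admissible error. By (\ref{sums}) and (\ref{increments}), the part $K_1$ equals $-\kappa_s\phi_s$ up to $C\eta^\theta L^Cx^{1-\theta}$. Using also the last condition in (\ref{H}), the part $K_2$ is at most $C\eta L^Cx^{1-\theta}$. Since $\eta^\theta=h^{1/8}$, the claim follows.

\emph{Step 3: solving (\ref{model}) in three stages.} We apply the Feynman--Kac formula to chains that jump from $z$ to $2z$ at rate at most $C/s$ and are killed at a nonnegative rate. Started from $z$, such a chain has mean at most $L^Cz$. Once $L$ is fixed and $\eta$ is small, the contribution of $E$ to $\phi_s(x)$ at each stage is therefore at most $x^{1-\theta}$.

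First, on the progression, $f_z=\phi_s(z)/z$ satisfies
$$-\partial_sf_z=2K_0(z,z)\beta_z(f_{2z}-f_z)-\kappa_s(z)f_z+E_s(z)/z .$$
Its terminal value is at most $2z^{-\theta}$ in absolute value, and this bound decreases in $z$. Hence $|\phi_s(z)|\le3z^{1-\theta}$.

Second, fix a real number $d$, and for $z\ge4|d|$ let $\psi_z=\phi_s(z+d)-\phi_s(z)$. At $x=z+d$, the only nonzero term of the sum in (\ref{model}) is the one indexed by $z$. Also $\Delta\phi_s(z+d,z)=\psi_{2z}-\psi_z+\Delta\phi_s(z,z)$. Therefore
\begin{align*}
-\partial_s\psi_z={}&K_0(z+d,z)\beta_z(\psi_{2z}-\psi_z)-\kappa_s(z+d)\psi_z+E_s(z+d)-E_s(z)\\
&+\big(K_0(z+d,z)-K_0(z,z)\big)\beta_z\Delta\phi_s(z,z)-\big(\kappa_s(z+d)-\kappa_s(z)\big)\phi_s(z).
\end{align*}
By the first stage, the second line is bounded by $C|d|z^{-\theta}/s$. The terminal value is bounded by $C|d|z^{-\theta}$. Both bounds decrease in $z$, so $|\phi_s(x)|\le C(\ln L)x^{1-\theta}$ whenever $|x-z|\le z/4$ for some $z$.

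Third, let $x$ be arbitrary. If $K_0(x,z)>0$, then $|(x+z)-2z|\le2z/4$. So the first two stages apply to $\phi_s(z)$ and $\phi_s(x+z)$. The coefficient of $\phi_s(x)$ in (\ref{model}) is nonpositive, and we get $\|\phi_s\|_0\le C\ln^2L$.

Returning to (\ref{N1}), we find $\|\phi_s\|_1\le C\ln^3L$. It remains to choose $L$ so that $C\ln^3L\le L^{1/8}$.
\end{proof}

\subsection{A hydrodynamic limit up to the last clusters}

A Marcus--Lushnikov process with parameter $N>0$ is a process $\hat\nu_s=N^{-1}\sum_j\delta_{x_j(s)}$ in which each pair of masses merges at rate $K/N$. All those considered here have total mass $\int y\,\hat\nu_s(dy)=1$. By homogeneity,
$$\nu^n_t=\frac1n\sum_j\delta_{nX^n_j(\tau)},\qquad t=1+n^p\tau ,$$
is such a process, with parameter $n$ and $\nu_1^n=\delta_1$. The sum runs over the nonzero masses.

\begin{prop}\label{hydro}
Let $n\ge1$ and $\bar t\ge1$. With probability at least $1-C'(\ell(\bar t)/n)^{1/6}$, we have for all $t\in[1,\bar t]$
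$$\ell(t)^\theta\|\nu_t^n-\nu_t\|\le C'\Big(\frac{\ell(t)}n\Big)^{1/3},\qquad\frac1{32M}\le\ell(t)\nu_t^n(1)\le\frac{\ell(L)}\eta .$$
\end{prop}

The number of clusters at time $t$ is thus of order $n/\ell(t)$. The error is small as soon as this number exceeds a large constant, whatever the value of $n$.

We first make two remarks. For $t_*\ge1$, define the rescaling of a path of measures $(\rho_t)$ by
$$\rho^{[t_*]}_s(\phi)=\ell(t_*)\int\phi\big(x/\ell(t_*)\big)\rho_{t_*s}(dx).$$
It preserves Smoluchowski's equation and the bounds of Lemma \ref{apriori}, (\ref{number}), (\ref{ordered}) and (\ref{local}). It turns $\nu^n$ into a Marcus--Lushnikov process with parameter $n/\ell(t_*)$, and it multiplies $\|\cdot\|$ by $\ell(t_*)^\theta$.

Also, for $\phi(y)=y^4$ we have $K\Delta\phi\le Cxy(x+y)^{2+\gamma}$. By Jensen's inequality, $g(s)=\EE\hat\nu_s(y^4)$ satisfies $g'\le Cg^{(2+\gamma)/3}$, whence
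\begin{equation}\label{moment}
g(s)^{p/3}\le g(1)^{p/3}+Cs .
\end{equation}

\begin{lem}\label{window}
There are $\delta,x_0,\varepsilon>0$, depending on $\eta$, with the following property. Let $\tilde\nu$ be any rescaling of $\nu$. Let $\hat\nu$ be a Marcus--Lushnikov process with parameter $N$, whose initial state is deterministic and satisfies
$$\|\hat\nu_1-\tilde\nu_1\|\le\varepsilon,\qquad\hat\nu_1((0,x_0])\le\delta .$$
Outside an event of probability at most $C'(1+\hat\nu_1(y^4))N^{-1/6}$, we have for all $s\in[1,L]$
$$\|\hat\nu_s-\tilde\nu_s\|\le L^{1/8}\|\hat\nu_1-\tilde\nu_1\|+N^{-1/3},\qquad\frac1{32M\ell(s)}\le\hat\nu_s(1)\le\frac1\eta,$$
and moreover $\ell(L)\,\hat\nu_L((0,x_0\ell(L)])\le\delta$.
\end{lem}

\begin{proof}
\emph{Step 1: choice of the constants.} Take $\delta=\min(1/L,h^{1/10})$. Lemma \ref{apriori} gives $\tilde\nu_1((0,x])\le C'x^p$. So we can choose $x_0$ such that $x_1=x_0\ell(L)$ satisfies $x_1\le a\eta/4$ and $\tilde\nu_1((0,2x_1])\le\delta/2$.

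Since $L\le T$, Proposition \ref{peaks} provides a single $\lambda$ for the whole interval $[1,L]$. Lemma \ref{apriori}, (\ref{local}) and the Cauchy--Schwarz inequality give
$$\int_{[x/2,4x]}y^\gamma d\tilde\nu_s\le\frac{8B}s,\qquad\int_{[x/2,4x]}y^\gamma\sqrt v\,d\tilde\nu_s\le Ch^{1/8}\le\frac{h^{1/10}}2 .$$
Together with (\ref{number}), this shows that $\tilde\nu$ satisfies (\ref{H}).

Put $\rho=\hat\nu-\tilde\nu$ and $\sigma=\inf\{s:\|\rho_s\|\ge\varepsilon_1\}$, and take $\varepsilon=L^{-1/8}\varepsilon_1/2$. We claim that $\varepsilon_1>0$ can be chosen so that
\begin{itemize}
\item[(i)] $\hat\nu_1((0,x_1])\le2\delta$ and $\hat\nu_1(1)\le1/\eta-1$;
\item[(ii)] for $s\le L$ with $s<\sigma$, the measure $\hat\nu_s$ satisfies (\ref{H}), and the clusters with masses in $[a\ell(s)/2,8M\ell(s)]$ carry at least a quarter of the total mass.
\end{itemize}
For (i), use the assumption on $(0,x_0]$ and test $\rho_1$ against Lipschitz cutoffs that vanish on $(0,x_0/2]$. The bound on the mass in (ii) follows in the same way from Lemma \ref{apriori}. The total number of clusters cannot increase, which gives the last condition in (\ref{H}). Neither can the number of clusters in $(0,x_0]$, which gives the first two conditions for $x\le x_0/2$. For $x\ge x_0/2$, test $\rho_s$ against $y^\gamma f(y/x)$ and $y^\gamma\sqrt{v(y)}f(y/x)$, where $f$ is Lipschitz and $\un_{[1,2]}\le f\le\un_{[1/2,4]}$. Since $\sqrt v$ is a Lipschitz function of $\ln y$, these functions have $\|\cdot\|_1$-norm at most $Cx^{\theta-p}\le C'$. This proves the claim.

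We may assume that $N\ge1$ and $N^{-1/3}<\varepsilon_1/2$, since otherwise the lemma is trivial for $C'$ large.

\emph{Step 2: the noise.} Define $R$ by $\hat\nu_s=\hat\nu_1+\int_1^sQ(\hat\nu_u)du+R_s$. Then $R_s(\phi)$ is a martingale minus
$$\frac1{2N}\int_1^s\!\!\int K(y,y)\Delta\phi(y,y)\,\hat\nu_u(dy)\,du .$$
Take $\phi=\un_{(x,\infty)}$ and put $m_4=1+\hat\nu_1(y^4)$. The integrand vanishes for $y\le x/2$. By (i) and (\ref{moment}), the supremum of this correction in absolute value has mean at most $C'm_4N^{-1}\min(1,x^{-3})$.

The jumps of the martingale are $\pm1/N$, and there are at most $N/\eta$ of them. There are also at most $2G$ of them, where $G$ counts the initial clusters larger than $x$ together with the upward jumps. These $G$ objects correspond to disjoint pieces of mass, each larger than $x$, and all lying in clusters larger than $x$ at time $L$. Hence $G\le Nx^{-4}\hat\nu_L(y^4)$. Doob's inequality now gives
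$$\EE\sup_{s\le L}|R_s((x,\infty))|\le C'm_4N^{-1/2}\min(1,x^{-2}).$$
Consequently $R^*=\sup_{s\le L}\int(1+x^\gamma)x^{-\theta}|R_s((x,\infty))|dx$ has mean at most $C'm_4N^{-1/2}$.

\emph{Step 3: a pathwise estimate.} With $b=(\hat\nu+\tilde\nu)/2$ we have the identity
$$Q(\hat\nu_s)(\phi)-Q(\tilde\nu_s)(\phi)=\rho_s(\cL_s\phi).$$
Fix a sample path and $t\le\min(\sigma,L)$. By (ii), Lemma \ref{linear} applies; let $(\phi_s)$ be a solution given by that lemma. The path $\rho-R$ is absolutely continuous for the total variation norm with weight $1+x$, and $|\phi_s|+|\cL_s\phi_s|\le C'(1+x)$. We may therefore differentiate $(\rho_s-R_s)(\phi_s)$, and we obtain
$$\rho_t(\phi_t)=\rho_1(\phi_1)+R_t(\phi_t)+\int_1^tR_s(\cL_s\phi_s)ds .$$
Using (\ref{loss}) and taking the supremum over $\phi_t$, we get $\|\rho_t\|\le L^{1/8}\|\rho_1\|+C'R^*$. Outside an event of probability $C'm_4N^{-1/6}$, the last term is at most $N^{-1/3}$. The right side is then less than $\varepsilon_1$, so $\sigma>L$ by right-continuity. With (i) and (ii), this proves the assertions that hold for all $s$.

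\emph{Step 4: the smallest clusters.} Let $U_s=\hat\nu_s((0,x_1])$. By (ii), before $\sigma$ each cluster counted by $U$ is absorbed at rate at least $A(8M)^{-p}/(4s)\ge2/(ps)$. Hence $\ell(s)^2U_s$, stopped at $\sigma$, is a supermartingale on $[1,L]$, and it starts below $2\delta$. The process $U$ is nonincreasing with jumps of size at most $2/N$, so the martingale part has variance at most $C'/N$. Outside an event of probability $C'/N$, we thus have $\ell(L)^2U_L\le3\delta$ on $\{\sigma>L\}$. Since $\ell(L)\ge3$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hydro}]
We may assume that $\ell(\bar t)/n\le\varepsilon^3$. For $L^j\le\bar t$, put
$$N_j=n/\ell(L^j),\qquad e_j=\ell(L^j)^\theta\|\nu^n_{L^j}-\nu_{L^j}\|.$$
Using the Markov property, apply Lemma \ref{window} successively to the rescalings by $L^j$. We have $e_0=0$ and $\ell(L)^\theta=L^{1/8}$. If $e_j\le N_j^{-1/3}$ and the conclusion of the lemma holds at step $j$, then
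$$e_{j+1}\le2L^{1/4}N_j^{-1/3}\le\ell(L)^{1/3}N_j^{-1/3}=N_{j+1}^{-1/3},$$
because $L\ge2^{12}$. The last assertion of the lemma is the other hypothesis needed at step $j+1$. By (\ref{moment}), the rescaled fourth moments have bounded means. The probability that some step fails is therefore at most $C'\sum_jN_j^{-1/6}\le C'(\ell(\bar t)/n)^{1/6}$.
\end{proof}

\subsection{Non-convergence and singularity}

We need the following compactness property, which holds for every kernel (\ref{kernel}).

\begin{lem}\label{compact}
Suppose that, for each $\tau>0$, the number of clusters of $X^n(\tau)$ is tight in $n$. Then every subsequence of $(X^n)$ has a further subsequence whose finite-dimensional distributions converge to those of an eternal $K$-coalescent.
\end{lem}

\begin{proof}
Extract a subsequence along which $X^n(1/j)$ converges in law for every $j$. The limits are carried by $\bigcup_k\cS_k$. The kernel is bounded on $(0,1]^2$, and merging with a zero mass changes nothing. So the generator is a bounded operator on the continuous functions on $\cS_k$, and the coalescent is Feller on each $\cS_k$. The finite-dimensional distributions thus converge to those of a $K$-coalescent on $(0,\infty)$. Finally $g(\tau)=\EE\sum_jX^n_j(\tau)^2$ satisfies $g'\le Cg^\gamma$, so $g(\tau)^p\le n^{-p}+C\tau$. In the limit, the largest mass is monotone and tends to 0 with $\tau$.
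\end{proof}

Define, for $\bx\in\Sd$, real $n\ge1$ and $\tau>0$,
$$\Theta(\bx)=\sum_jx_j^{1+i\omega},\qquad\Psi_n(\tau)=n^{-i\omega}m(1+n^p\tau).$$
With $t=1+n^p\tau$ and $e=\ell(t)^\theta\|\nu^n_t-\nu_t\|$, we have
$$|\Theta(X^n(\tau))-\Psi_n(\tau)|=|(\nu_t^n-\nu_t)(xZ)|\le C\sqrt e .$$
To see this, rescale so that $\ell(t)=1$, and let $g(x)=\min(1,(2-x/H)_+)$ with $H\ge1$. The functions $xg$ and $xZg$ have $\|\cdot\|_1$-norm at most $CH$. Both measures have total mass 1, so the integral of $x(1-g)$ is at most $M/H+CHe$ for each of them. Now take $H=\max(1,e^{-1/2})$.

Let $n^{-p}\le\tau\le1/2$, so that $\ell(t)/n\le2\tau$. By Proposition \ref{hydro}, with probability at least $1-C'\tau^{1/6}$ we have for all $u\le\tau$
\begin{equation}\label{track}
|\Theta(X^n(u))-\Psi_n(u)|\le C'\tau^{1/6},\qquad\frac1{32M}\le(u+n^{-p})^{1/p}\,\#X^n(u)\le\frac{\ell(L)}\eta ,
\end{equation}
where $\#$ denotes the number of clusters. This number is nonincreasing and $\tau$ is arbitrarily small, so the hypothesis of Lemma \ref{compact} holds. Since $\Theta$ is bounded, and continuous on each $\cS_k$, convergence in law of $X^n(\tau)$ along a subsequence implies that of $\Theta(X^n(\tau))$.

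By Proposition \ref{peaks}, $|\Psi_n|\ge0.9$, and with $\varrho=Ch^{3/4}$ we have, for $\lambda\ge1$,
\begin{equation}\label{lip}
|\Psi_n(\lambda\tau)-\Psi_n(\tau)|\le\varrho\ln\lambda,\qquad|\Psi_{\lambda n}(\tau)-\lambda^{-i\omega}\Psi_n(\tau)|\le\varrho\ln\lambda .
\end{equation}
For $1\le\lambda\le\sqrt2$ we have $|\lambda^{-i\omega}-1|\ge4\log_2\lambda$, and therefore
\begin{equation}\label{apart}
|\Psi_{\lambda n}(\tau)-\Psi_n(\tau)|\ge5\ln\lambda .
\end{equation}
We can now prove the three assertions of Theorem \ref{main}.

\medskip
\emph{Assertion 1.} For $\tau$ small and $n$ large, (\ref{track}) gives $|\EE\Theta(X^n(\tau))-\Psi_n(\tau)|\le1/4$. By (\ref{apart}), the values of $\EE\Theta(X^n(\tau))$ at $n$ and at $\lfloor\sqrt2n\rfloor$ differ by more than 1. So $X^n(\tau)$ does not converge in law.

\medskip
\emph{Assertion 2.} Let $X^{n,k}$ be the state with $k$ clusters, and put
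$$\tau_-=\tfrac12(64Mk)^{-p},\qquad\tau_+=\big(2\ell(L)/(\eta k)\big)^p .$$
Apply (\ref{track}) with $\tau=\tau_+$ and $n^{-p}\le\tau_-$. On that event, $X^{n,k}=X^n(u)$ for some $u\in[\tau_-,\tau_+]$. The ratio $\tau_+/\tau_-$ does not depend on $k$, and $\varrho\ln(\tau_+/\tau_-)\le Ch^{3/4}\ln(1/h)\le1/8$. By (\ref{lip}), for $k$ large and then $n$ large,
$$|\EE\Theta(X^{n,k})-\Psi_n(\tau_+)|\le1/4 .$$
We conclude with (\ref{apart}) as before.

\medskip
\emph{Assertion 3.} By (\ref{lip}) and Ascoli's theorem, there is a sequence $n_j\to\infty$ along which $\Psi_{\lambda n_j}(\tau)$ converges to some $\Psi^\lambda(\tau)$, locally uniformly in $(\lambda,\tau)\in[1,\sqrt2]\times(0,\infty)$. For each $\lambda$, apply Lemma \ref{compact} to the subsequence indexed by $\lfloor\lambda n_j\rfloor$, and call $\PP_\lambda$ one of the limits. By (\ref{track}),
$$\EE_\lambda|\Theta(X(\tau))-\Psi^\lambda(\tau)|\le C'\tau^{1/6}.$$
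Hence $\PP_\lambda$ gives probability one to the event
$$\Omega_\lambda=\Big\{\lim_{l\to\infty}\big(\Theta(X(2^{-l}))-\Psi^\lambda(2^{-l})\big)=0\Big\},$$
which is determined by the restriction of $X$ to any interval $(0,\tau]$. By (\ref{apart}), $|\Psi^\lambda(\tau)-\Psi^{\lambda'}(\tau)|\ge5|\ln(\lambda/\lambda')|$ for all $\tau$. The events $\Omega_\lambda$ are thus pairwise disjoint, and Theorem \ref{main} is proved.\qed

\section{A sufficient condition for convergence}

In this section $K$ is given by (\ref{kernel}) with $\gamma+\|w-1\|_{\mathcal C^2}\le\epsilon\le1/4$, and $C$ denotes an absolute constant. Then $K\ge(x^\gamma+y^\gamma)/4$, and the partial derivatives of $K$ of order $l=1,2$ are bounded by $C\epsilon(x+y)^{\gamma-l}$. For Smoluchowski's equation, perturbations of the constant kernel were treated by Ca\~nizo and Throm \cite{CT}. We work directly with the particle system and, in the spirit of Lindeberg's method, change the initial state one merger at a time.

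\subsection{Second derivatives of the semigroup}

A continuous function $u$ on $\cS_k$ can be seen, for each $m\le k$, as a symmetric function on the simplex $\{x_1,\dots,x_m>0,\ \sum x_j=1\}$. A \emph{transfer} is a derivative of the form $\partial_a-\partial_b$. Let $H_m(u)$ be the supremum of $|\partial\partial'u|$ over this simplex and over all transfers $\partial,\partial'$, with $H_1(u)=0$. Let $\mathcal F_k$ be the Banach space of continuous functions on $\cS_k$ that are $\mathcal C^2$ on each of these simplices and have a finite norm $\|u\|_\infty+\max_{m\le k}H_m(u)$.

The generator of the coalescent is
$$\mathcal Qu=\sum_{i<j}K(x_i,x_j)\,g_{ij},\qquad g_{ij}(\bx)=u(\bx^{ij})-u(\bx),$$
where $\bx^{ij}$ is obtained by merging the masses $i$ and $j$.

\begin{lem}\label{merge}
Let $u\in\mathcal F_k$ and let $\bx$ have $m\le k$ clusters. Then $|g_{ij}|\le\frac12x_ix_jH_m(u)$. For every transfer $\partial$, we have $|\partial g_{ij}|\le(x_i+x_j)H_m(u)$. If $\partial$ does not involve the index $j$, then $|\partial g_{ij}|\le x_jH_m(u)$.
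\end{lem}

\begin{proof}
For $s\in[-x_i,x_j]$, let $\varphi(s)$ be the value of $u$ when $(x_i,x_j)$ is replaced by $(x_i+s,x_j-s)$. Then $\varphi$ equals $u(\bx^{ij})$ at both ends, and $|\varphi''|\le H_m(u)$. This gives the first bound. It also gives the second one for $\partial=\pm(\partial_i-\partial_j)$, since then $\partial g_{ij}=\mp\varphi'(0)$. If $\partial$ does not involve $j$, differentiate $g_{ij}=\int_0^{x_j}\varphi'(s)ds$ under the integral sign. The case where $\partial$ does not involve $i$ is symmetric.
\end{proof}

Let $\mathcal P$ be the algebra generated by the constants and the functions $\sum_jx_j^q$, $q=2,3,\dots$. It is dense in the continuous functions on $\Sd$ by the Stone--Weierstrass theorem. Each $f\in\mathcal P$ satisfies $H(f):=\sup_mH_m(f)<\infty$.

\begin{prop}\label{hessian}
Let $f\in\mathcal P$ and $u_\tau(\bx)=\EE_{\bx}f(X(\tau))$. If $\epsilon$ is smaller than an absolute constant, then
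$$H_m(u_\tau)\le2\sqrt m\,H(f)\qquad\mbox{for all }m\ge1,\ \tau\ge0 .$$
\end{prop}

\begin{proof}
Let $u\in\mathcal F_k$, let $\bx$ have $m$ clusters with $2\le m\le k$, and let $\partial,\partial'$ be transfers. Put
$$\Sigma=\sum_{i<j}K(x_i,x_j)\ge\frac{m-1}4\sum_jx_j^\gamma .$$
Expand $\partial\partial'\mathcal Qu$ by Leibniz's rule. After a merger, a transfer becomes another transfer or zero. So the terms in which $K$ is not differentiated add up to $-\Sigma\,\partial\partial'u$, plus a quantity bounded by $\Sigma H_{m-1}(u)$.

The remaining terms concern pairs that meet the set $S$ of the at most four indices involved in $\partial$ and $\partial'$. By Lemma \ref{merge}, a pair with $i\in S$ and $j\notin S$ contributes at most
$$C\epsilon(x_i+x_j)^{\gamma-1}x_jH_m(u)\le C\epsilon x_j^\gamma H_m(u).$$
Each of the at most six pairs inside $S$ contributes at most $C\epsilon(x_i^\gamma+x_j^\gamma)H_m(u)$. For $\epsilon$ small we obtain
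\begin{equation}\label{key}
\big|\partial\partial'\mathcal Qu+\Sigma\,\partial\partial'u\big|\le\Sigma\Big(H_{m-1}(u)+\frac{H_m(u)}{2(m-1)}\Big).
\end{equation}

In particular $\mathcal Q$ is a bounded operator on $\mathcal F_k$. So $u_\tau=e^{\tau\mathcal Q}f$ belongs to $\mathcal F_k$, and $\bar H_m=\sup_{s\le\tau}H_m(u_s)$ is finite. For fixed $\bx$, (\ref{key}) is a differential inequality for $s\mapsto\partial\partial'u_s(\bx)$. It gives
$$\bar H_m\le\max\Big(H(f),\ \bar H_{m-1}+\frac{\bar H_m}{2(m-1)}\Big).$$
By induction, $\bar H_m\le H(f)\prod_{j=1}^{m-1}\big(1-\frac1{2j}\big)^{-1}\le2\sqrt m\,H(f)$.
\end{proof}

\subsection{Application to Theorem \ref{positive}}

Fix $f\in\mathcal P$ and write $|\bx|^2=\sum_jx_j^2$. Let $\bx\in\cS_k$ and $\mathbf y\in\cS_{k'}$. Represent them as partitions of $[0,1]$ into intervals. Their common refinement has at most $k+k'$ pieces, and both are obtained from it by mergers. A merger of $x_i$ and $x_j$ increases $|\cdot|^2$ by $2x_ix_j$. Lemma \ref{merge} and Proposition \ref{hessian} therefore give
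$$|u_\tau(\bx)-u_\tau(\mathbf y)|\le\tfrac12H(f)\sqrt{k+k'}\,\big(|\bx|^2+|\mathbf y|^2\big).$$
Take for $\bx$ and $\mathbf y$ the states with $n$ and $n'\in[n,2n]$ equal masses. Summing over dyadic values of $n$, we see that $\EE f(X^n(\tau))$ has a limit $u^\infty_\tau$, reached at rate $CH(f)n^{-1/2}$. Hence $X^n(\tau)$ converges in law. Since $|\bx|^2\ge1/k$ on $\cS_k$, we also get
\begin{equation}\label{universal}
|u_\tau(\bx)-u_\tau^\infty|\le CH(f)\sqrt k\,|\bx|^2\qquad\mbox{for all }\bx\in\cS_k,\ \tau\ge0 .
\end{equation}

Suppose that $\gamma>0$. To see that no mass is lost in the limit, let $\Gamma(\bx)=\sum_j\sqrt{x_j}$. For ranked masses, H\"older's inequality and $\gamma<1/2$ give
$$-\mathcal Q\Gamma\ge\frac14\sum_j(j-1)x_j^{\gamma+1/2}\ge c_\gamma\Big(\sum_{j\ge2}\sqrt{x_j}\Big)^{1+2\gamma}\ge c_\gamma(\Gamma-1)^{1+2\gamma}.$$
By Jensen's inequality, $\EE\Gamma(X^n(\tau))$ is then bounded in $n$. As $\sum_{j>k}x_j\le\Gamma(\bx)/\sqrt k$, the limit has total mass 1.

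Suppose now that $\gamma=0$, so that $1/2\le K\le2$. From any finite state, the mean time needed to come down to $k$ clusters is at most $4/k$. Hence
$$\PP(\#X(\tau)>k)\le\frac4{k\tau},$$
both for $X^n$ and for every eternal $K$-coalescent. By Lemma \ref{compact}, an eternal $K$-coalescent exists and the limit of $X^n(\tau)$ has total mass 1.

Let $X$ be any eternal $K$-coalescent. Since $\mathcal Q|\cdot|^2\le2$ and $|X(s)|\to0$ as $s\to0$, we have $\EE|X(s)|^2\le2s$. Thus $\sqrt{\#X(s)}\,|X(s)|^2$ tends to 0 in probability. The Markov property and (\ref{universal}) give
$$\EE f(X(\tau))=\lim_{s\to0}u^\infty_{\tau-s}.$$
The right side does not depend on $X$. The one-dimensional distributions of $X$, and hence its law, are therefore unique. Lemma \ref{compact} then yields the convergence of the finite-dimensional distributions of $X^n$.\qed

\end{document}
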